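\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\cx}[1]{[\![#1]\!]}

\begin{document}

\title{Continuum limit for tensorial theories with a closure constraint: non perturbative existence and asymptotic freedom}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In this paper, we remove the ultraviolet cut-off from the rank $D$ quartic melonic group field theories on $\mathrm{U}(1)^d$ with a closure constraint, for all $d(D-2)\le 4$, at small fixed coupling and without any expansion. This includes the three just renormalisable quartic theories allowed by power counting. For these, the limit is a non Gau\ss ian, asymptotically free probability measure whose propagator decays like $p^{-2}(\log p)^{-D/(D+1)}$.
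\end{abstract}

\section{Introduction}

Any definition of quantum gravity as a sum over discrete geometries must eventually show that its regulator can be removed. Tensor models and group field theories generate such sums through their Feynman graphs, which are dual to triangulations \cite{colored}. When the action contains a Laplacian on the group, removing the regulator becomes a problem of renormalisation.

For rank $D$ theories with a closure constraint on a group of dimension $d$, power counting is governed by the integer $n=d(D-2)$. Carrozza, Oriti and Rivasseau \cite{COR} found five just renormalisable pairs $(D,d)$. Krajewski and Toriumi \cite{KT} recovered this list for $\mathrm U(1)^d$ from the scaling of Polchinski's equation. The pairs $(3,4)$, $(4,2)$, $(6,1)$ have $n=4$ and a marginal quartic interaction, while $(3,3)$, $(5,1)$ have $n=3$ and a marginal sextic one. These statements concern formal power series, as do the renormalisability \cite{SVT} and the asymptotic freedom \cite{Samary} of the $(6,1)$ model. They do not say whether the functional integral has a limit.

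The constructive results we know of stop short of the just renormalisable case. Lahoche built the quartic $(3,1)$ and $(4,1)$ models \cite{Lahoche1,Lahoche2}, and proposed $(5,1)$ and $(6,1)$ as the next steps. Lahoche, Oriti and Rivasseau \cite{LOR} solved the melonic approximation of the $(6,1)$ model and left the full construction open. That model has also been studied with truncated flow equations \cite{BL}. Without the closure constraint, the superrenormalisable models $T^4_3$ and $T^4_4$ are constructed in \cite{DR,RVT1,CF}, and a first step towards $T^4_5$ is taken in \cite{RVT2}.

Here we construct the quartic melonic theory for every pair with $n\le4$. All graphs, melonic or not, are accounted for, and only the mass, the wave function and the coupling are renormalised. For the three theories with $n=4$, the power counting of \cite{KT} is thereby replaced by the convergence of a sequence of probability measures.

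Several ingredients are borrowed. The diagonal form of the intermediate field and the closed equation for the melonic propagator appear in \cite{LOR}. Centring independent exponential variables on a self-consistent mean, and then treating their sums by Fourier analysis, is the maximum entropy method of Barvinok and Hartigan \cite{BH}. Separating small from large fields is standard in constructive field theory. What we add is a control of the closed equation at all scales, by two ordinary differential equations, and a bound on the fluctuations around its solution that is uniform in the cut-off.

The paper is organised as follows. Section \ref{sec:model} defines the models and states the result. Sections \ref{sec:flow} and \ref{sec:limit} solve the closed equation and remove its cut-off. Section \ref{sec:sigma} bounds the fluctuations, and section \ref{sec:final} completes the proof and lists the theories obtained. An appendix proves the kernel estimates.

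\section{Abelian tensorial theories and their continuum limit}
\label{sec:model}

Let $D\ge3$, $d\ge1$ and $n=d(D-2)\le4$. We regularise the theory by replacing $\mathrm U(1)$ with the group of $N$-th roots of unity, $N\ge8$. Momenta then lie in $\Gamma=(\Z/N\Z)^d$, which we identify with the integer points of $(-N/2,N/2]^d$. We write $\jb k=\max(1,|k|)$ and $e=(1,0,\dots,0)$. The lattice Laplacian has symbol
\[
\omega(k)=\sum_{i=1}^d\frac{\sin^2(\pi k_i/N)}{\sin^2(\pi/N)},\qquad \omega(e)=1,\qquad \frac4{\pi^2}|k|^2\le\omega(k)\le|k|^2 .
\]
The closure constraint $\Phi(hg_1,\dots,hg_D)=\Phi(g_1,\dots,g_D)$ means that the Fourier modes $\Phi_p\in\mathbb C$ are indexed by the $p\in\Gamma^D$ with $p_1+\dots+p_D=0$. Sums over $p$ always run over these modes, and $|p|=\max_c\jb{p_c}$. A \emph{site} is a pair $s=(c,k)$ made of a colour and a momentum. We write $s\in p$ if $p_c=k$.

The quartic melonic bubble of colour 1 is $\sum\Phi_{k,q}\overline\Phi_{k',q}\Phi_{k',q'}\overline\Phi_{k,q'}$, with $q,q'\in\Gamma^{D-1}$. The constraint forces $k=k'$. Summing over colours, the regularised theory is the probability measure
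\begin{equation}
d\nu_N\propto\exp\Big\{-\sum_p\Big(m_0^2+Z_0\sum_c\omega(p_c)\Big)|\Phi_p|^2-\frac{\lambda_0}2\sum_s\Big(\sum_{p\ni s}|\Phi_p|^2\Big)^2\Big\}\prod_p d\overline\Phi_pd\Phi_p ,
\label{measure}
\end{equation}
which is well defined for $\lambda_0>0$ and any real $m_0^2$.

Set
\[
\eta=\frac D{D+1},\qquad \kappa=\frac{\pi^2}{(D-1)^{d/2}},\qquad
\beta=\begin{cases}2\kappa\,\dfrac{D+1}{D-1}&\text{if }n=4,\\[2mm] 0&\text{if }n<4.\end{cases}
\]
Given a renormalised coupling $\lambda$, we define for $\ell\ge1$
\begin{equation}
g(\ell)=\frac{\lambda}{1+\beta\lambda\log\ell},\quad z(\ell)=(1+\beta\lambda\log\ell)^\eta,\quad F(\ell)=z(\ell)\ell^2,\quad v(\ell)=g(\ell)z(\ell)^2 .
\end{equation}
For a momentum $k$, we write $g(k)$ for $g(\jb k)$, and similarly for $z$, $F$ and $v$.

\begin{theorem}
\label{main}
Let $n\le4$ and $m>0$. There is $\lambda_*>0$ such that, for every $0<\lambda\le\lambda_*$, one can choose $m_0^2$, $Z_0$ and $\lambda_0$ as functions of $N$ with the following properties.
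\begin{enumerate}
\item[(i)] Uniformly in $N$, we have $Z_0=(1+O(\lambda))\,z(N)$ and $\lambda_0/Z_0^2=(1+O(\lambda))\,g(N)$.
\item[(ii)] As $N\to\infty$, $\nu_N$ converges weakly to a probability measure $\nu$ on $H^{-b}(\mathrm U(1)^{dD})$, for any $b>\frac12d(D-1)-1$. All the moments of the modes converge.
\item[(iii)] Uniformly over all modes,
\[
\E_\nu|\Phi_p|^2=\frac{1+O(\lambda)}{m^2+\sum_c|p_c|^2\,(1+\beta\lambda\log\jb{p_c})^{D/(D+1)}} .
\]
\item[(iv)] The measure $\nu$ is not Gau\ss ian. For $p=0$ and $p'=(e,-e,0,\dots,0)$,
\[
\mathrm{Cov}_\nu\big(|\Phi_p|^2,|\Phi_{p'}|^2\big)=-\frac{(D-2)\lambda}{m^4(m^2+2)^2}+O(\lambda^{3/2}).
\]
\item[(v)] Let $n=4$ and let $G$ be the limiting melonic propagator of section \ref{sec:limit}. For every site $s$,
\[
\lim_{L\to\infty}\sum_{p\ni s,\ |p|<L}\big(|\Phi_p|^2-G_p\big)=0\quad\text{in }L^2(\nu).
\]
In particular, $\nu$ is singular with respect to every Gau\ss ian measure with independent non degenerate modes.
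\end{enumerate}
\end{theorem}

The constants in $O(\cdot)$, $\lesssim$ and $\asymp$, as well as the generic positive constants $c$ and $C$, depend only on $D$, $d$ and $m$. The threshold $\lambda_*$ is chosen last. The functions $z$, $v$ and $1/g$ are non decreasing, and between $\ell$ and $\ell'\ge\ell$ they grow at most by a factor $(\ell'/\ell)^{\beta\lambda}$. Hence, when they multiply a fixed non zero power of $\ell$, a sum over dyadic scales is bounded by its extreme term. We use this without further comment.

\section{Flow equations for the melonic propagator}
\label{sec:flow}

A function on $\Gamma$ is called \emph{symmetric} if it is invariant under permutations and sign changes of the components of $k$. To a symmetric $f>0$ we associate
\[
G_p=\frac1{\sum_cf(p_c)},\qquad A(k)=\sum_{p\ni(1,k)}G_p,\qquad B(k)=\sum_{p\ni(1,k)}G_p^2 .
\]
Suppose that $f$ solves the closed equation
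\begin{equation}
f=m_0^2/D+Z_0\,\omega+\lambda_0A .
\label{closed}
\end{equation}
Let $\mu_G$ be the complex Gau\ss ian measure with covariance $G$. Completing the square in \eqref{measure} gives the exact identity
\begin{equation}
d\nu_N\propto\exp\Big\{-\frac{\lambda_0}2\sum_sX_s^2\Big\}d\mu_G,\qquad X_s=\sum_{p\ni s}\big(|\Phi_p|^2-G_p\big).
\label{centred}
\end{equation}

With $\mu=m^2/D$, we fix the bare parameters by the renormalisation conditions
\begin{equation}
f(0)=\mu,\qquad f(e)=\mu+1,\qquad \lambda_0^{-1}+B(0)=\lambda^{-1}.
\label{conditions}
\end{equation}
The subtraction operator $TV=V-V(0)-(V(e)-V(0))\,\omega$ annihilates constants and $\omega$. Applying it to \eqref{closed} eliminates the bare parameters and leaves
\begin{equation}
H_\lambda(f):=\big(1-\lambda B(0)\big)Tf-\lambda\,TA=0 .
\label{H}
\end{equation}
Conversely, let $f$ solve \eqref{H} and put $w_0=\lambda^{-1}-B(0)$. There are numbers $a_0$ and $y_0$ with
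\begin{equation}
w_0f-A=a_0+y_0\,\omega .
\label{bare}
\end{equation}
If $w_0>0$, this is \eqref{closed} with $\lambda_0=1/w_0$, $Z_0=y_0/w_0$ and $m_0^2=Da_0/w_0$.

Let $\nabla^r$ denote any product of $r$ forward lattice differences. We call $f$ \emph{admissible} if it is symmetric, $f(0)=\mu$, $f(e)=\mu+1$ and
\begin{equation}
f(k)\ge F(k)/K,\qquad |\nabla^rf(k)|\le KF(k)\jb k^{-r}\quad(0\le r\le3).
\label{adm}
\end{equation}
It is \emph{strictly admissible} if these inequalities are strict. The constant $K=K(D,d,m)$ is fixed so that, at each point $k$, they hold with $K/2$ in place of $K$ for all the functions $\mu+\zeta\omega$ with $z(k)/2\le\zeta\le2z(k)$. This is possible because $|\nabla^r\omega(k)|\lesssim\jb k^{2-r}$.

We now introduce a Schwinger parameter $\alpha$. Let $h_\alpha=\ee^{-\alpha f}$ and let $W_\alpha$ be the convolution of $D-1$ copies of $h_\alpha$. Then
\[
A=\int_0^\infty h_\alpha W_\alpha\,d\alpha,\qquad B=\int_0^\infty\alpha\,h_\alpha W_\alpha\,d\alpha .
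\]
The scale $\ell_\alpha$ is defined by $\alpha F(\ell_\alpha)=1$ for $\alpha\le1$, and by $\ell_\alpha=1$ for $\alpha\ge1$. For $\alpha\le1$ we have $|d\alpha|\asymp d\ell/(z\ell^3)$. For a symmetric function $V$, put
\[
I_\alpha[V]=h_\alpha V-V(0)+\alpha V(0)f-\big(V(e)-V(0)\big)\omega .
\]
The running parameters collect the local parts coming from scales above $\ell$,
\begin{equation}
w(\ell)=w_0+\int_0^{1/F(\ell)}\!\!\alpha W_\alpha(0)\,d\alpha,\qquad
y(\ell)=y_0+\int_0^{1/F(\ell)}\!\!\big(W_\alpha(e)-W_\alpha(0)\big)d\alpha .
\label{running}
\end{equation}
Subtracting from \eqref{bare} its value at $k=0$, we get for every $\ell\ge1$
\begin{equation}
w(\ell)(f-\mu)-y(\ell)\,\omega=R_\ell-R_\ell(0),\qquad
R_\ell=\int_0^{1/F(\ell)}\!\!I_\alpha[W_\alpha]\,d\alpha+\int_{1/F(\ell)}^\infty\!\!h_\alpha W_\alpha\,d\alpha .
\label{scale}
\end{equation}
The following estimates are proved in the appendix.

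\begin{lemma}
\label{kernels}
Let $f$ be admissible and $0\le r\le3$. In (a) and (b) we write $\ell=\ell_\alpha$, and we allow $N=\infty$, meaning $\Gamma=\Z^d$ and $\omega=|k|^2$.
\begin{enumerate}
\item[(a)] For $r\le2$ we have $|\nabla^rh_\alpha(k)|\lesssim\ell^{-r}\ee^{-c|k|^2/\ell^2-c\alpha}$. For $r=3$ the same holds with $\ell^{-2}\jb k^{-1}$ in place of $\ell^{-r}$. Moreover $\|\nabla^rW_\alpha\|_\infty\lesssim\ell^{n-r}\ee^{-c\alpha}$, and $\|\nabla^rW_\alpha\|_\infty\lesssim N^n\ell^{-r}$ for $r\le2$.
\item[(b)] Let $\alpha\le1$ and let $V$ be symmetric, with $\|\nabla^jV\|_\infty\lesssim\ell^{4-j}$ for $j\le3$ and $\|\nabla^2V\|_\infty\lesssim\ell N$. Then $|\nabla^rI_\alpha[V](k)|\lesssim\ell\jb k^{3-r}(1+\jb k/\ell)^3$. This applies to $V=W_\alpha$.
\item[(c)] For all $k$ and $\ell\ge1$, we have $|R_\ell(k)|\lesssim\ell^2z(\ell)^{-1}(1+|k|/\ell)^6$. If $\ell=\jb k$, then $|\nabla^rR_\ell(k)|\lesssim\ell^{2-r}/z(\ell)$.
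\end{enumerate}
\end{lemma}

The main point of this section is that a solution obeying the crude bounds \eqref{adm} automatically obeys sharp ones.

\begin{proposition}
\label{apriori}
Let $0<\lambda\le\lambda_*$. Every admissible solution of \eqref{H} is strictly admissible and satisfies
\[
f(k)=\mu+(1+O(\lambda))z(k)\omega(k),\qquad w_0=\frac{1+O(\lambda)}{v(N)},\qquad \frac{y_0}{w_0}=(1+O(\lambda))z(N).
\]
\end{proposition}

\begin{proof}
Put $Z=y/w$ and $t=\log\ell$. We first show that
\begin{equation}
Z(\ell)/z(\ell)=1+O(\lambda),\qquad w(\ell)v(\ell)=1+O(\lambda)\qquad(1\le\ell\le N).
\label{sharp}
\end{equation}
Since $\alpha^2W_\alpha(0)\lesssim1$, the definition of $w_0$ gives
\[
w(1)=\frac1\lambda+\int_0^1\alpha(1-\ee^{-\alpha\mu})W_\alpha(0)\,d\alpha-\int_1^\infty\alpha\,\ee^{-\alpha\mu}W_\alpha(0)\,d\alpha=\frac1\lambda+O(1).
\]
Equation \eqref{scale} at $k=e$ gives $y(1)=w(1)+O(1)$. Thus \eqref{sharp} holds at $\ell=1$. If $n<4$, both integrals in \eqref{running} are $O(1)$ by Lemma \ref{kernels}(a), and \eqref{sharp} follows for all $\ell$.

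Now let $n=4$. We work on the largest subinterval $[1,\ell_1]$ of $[1,N]$ on which $Z/z$ and $wv$ stay in $[\frac12,2]$. Set
\[
\alpha=1/F(\ell),\qquad a=\alpha Z(\ell)\asymp\ell^{-2},\qquad \varepsilon=g(\ell)+\ell^{-2}+\ell^2/N^2 .
\]
By \eqref{scale}, Lemma \ref{kernels}(c) and $\omega=|k|^2+O(|k|^4/N^2)$, we have
\[
\big|\alpha f(k)-a|k|^2\big|\lesssim\varepsilon\,(1+|k|/\ell)^6 .
\]
Let $h^0$ be the periodisation of $\ee^{-a|k|^2}$ and let $W^0$ be its $(D-1)$-fold convolution. Then $|h_\alpha-h^0|\lesssim\varepsilon\,\ee^{-c|k|^2/\ell^2}$. We replace the factors of $W_\alpha$ by $h^0$ one at a time, and let the differences act on a factor which is not being replaced. This yields $\|\nabla^r(W_\alpha-W^0)\|_\infty\lesssim\varepsilon\ell^{4-r}$ for $r\le2$.

By Poisson summation, the convolution of $D-1$ copies of $\ee^{-a|k|^2}$ on $\Z^d$ equals $\kappa a^{-2}\ee^{-a|k|^2/(D-1)}(1+O(\ee^{-c/a}))$, and $W^0$ is its periodisation. The periodic images of the Gau\ss ian term contribute $O(\ell^{4-r}\ee^{-cN^2/\ell^2})$ to differences of order $r\le2$ near the origin. For symmetric $V$, the number $V(e)-V(0)$ is half a second difference. Therefore
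\[
W_\alpha(0)=\frac{\kappa}{a^2}\,(1+O(\varepsilon)),\qquad W_\alpha(e)-W_\alpha(0)=-\frac{\kappa}{(D-1)a}\,(1+O(\varepsilon)).
\]
Let $\hat g=w/y^2=1/(Z^2w)$. Differentiating \eqref{running}, with $d\alpha/dt=-\alpha(2+O(g))$, we obtain the flow equations
\begin{equation}
\frac{d\log w}{dt}=-2\kappa\,\hat g\,(1+O(\varepsilon)),\qquad \frac{d\log y}{dt}=\frac{2\kappa}{D-1}\,\hat g\,(1+O(\varepsilon)).
\label{flow}
\end{equation}
They imply $d(1/\hat g)/dt=\beta+O(\varepsilon)$ and $d\log Z/dt=\eta\beta\hat g\,(1+O(\varepsilon))$. Since $\int_0^t\varepsilon\,dt'\lesssim1+\log(\lambda/g)$, the first relation gives
\[
1/\hat g=1/g+O\big(1+\log(\lambda/g)\big),
\]
so that $\hat g/g=1+O(\lambda)$. Since $d\log z/dt=\eta\beta g$, the second one gives
\[
\Big|\frac d{dt}\log\frac Zz\Big|\lesssim g^2\big(1+\log(\lambda/g)\big)+\lambda\big(\ell^{-2}+\ell^2/N^2\big).
\]
The right hand side has integral $O(\lambda)$, because $dg=-\beta g^2dt$. Hence $Z/z=1+O(\lambda)$ and $wv=(z/Z)^2g/\hat g=1+O(\lambda)$ on $[1,\ell_1]$. For small $\lambda$, continuity forces $\ell_1=N$, which proves \eqref{sharp}.

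Finally, we use \eqref{scale} with $\ell=\jb k\le N$. Lemma \ref{kernels}(c) and \eqref{sharp} give
\[
\big|\nabla^r\big(f-\mu-Z(\ell)\omega\big)(k)\big|\lesssim g(k)F(k)\jb k^{-r}\qquad(r\le3).
\]
This proves the formula for $f$ and, by the choice of $K$, strict admissibility. The last bound of Lemma \ref{kernels}(a) gives $w(N)-w_0=O(z(N)^{-2})$ and $y(N)-y_0=O(z(N)^{-1})$. Both are relative errors of order $g(N)\le\lambda$.
\end{proof}

Existence now follows from the homotopy invariance of the Brouwer degree \cite{LS}, in the following form. Let $\mathcal O$ be a bounded, relatively open subset of $[0,\lambda]\times\mathbb R^J$, and let $H:\overline{\mathcal O}\to\mathbb R^J$ be continuous, with no zero in $\overline{\mathcal O}\setminus\mathcal O$. Then the degree of $H$ at $0$ is the same on all the slices of $\mathcal O$.

We take for $\mathcal O$ the set of pairs $(\lambda',f)$ such that $f$ is strictly admissible at coupling $\lambda'$. Both $f-\mu-\omega$ and $H_{\lambda'}(f)$ lie in the finite dimensional space of symmetric functions that vanish at $0$ and $e$. At $\lambda'=0$ we have $H_0(f)=f-\mu-\omega$. Its only zero is strictly admissible, so the degree is 1. Proposition \ref{apriori} excludes boundary zeros for $\lambda'>0$. Therefore \eqref{H} has an admissible solution $f_N$ for every $N$. We pick one. It has $w_0>0$, so it defines bare parameters through \eqref{bare}, and these satisfy Theorem \ref{main}(i).

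\section{Removing the cut-off in the closed equation}
\label{sec:limit}

We first record some sums over modes. For $L\ge1$ and $s=(c,k)$, set $L_s=\max(L,\jb k)$. By admissibility, $G_p\asymp1/F(|p|)$. The number of modes with $|p|\le\ell$ is $O(\ell^{n+d})$. It is $O(\ell^n)$ if one site is prescribed, and $O(\ell^{n-d})$ if two are. Summing over dyadic shells, we get for $s\ne s'$ and $\bar L=\max(L_s,L_{s'})$
\begin{equation}
\sum_{|p|<L}G_p^2\lesssim\frac{L^d}{z(L)^2},\qquad
\sum_{\substack{p\ni s,s'\\|p|\ge L}}G_p^2\lesssim\frac{\bar L^{-d}}{z(\bar L)^2},\qquad
\sum_{\substack{p\ni s\\|p|\ge L}}\varphi(|p|)\lesssim L_s^4\,\varphi(L_s),
\label{sums}
\end{equation}
where $\varphi$ is either $F^{-4}$ or $vF^{-3}$. Similarly,
\begin{equation}
\sum_{p\ni s,\ |p|\ge L}G_p^2\lesssim\int_L^\infty\frac{\ell^{n-5}\,d\ell}{z(\ell)^2}.
\label{tail}
\end{equation}
This tends to $0$ as $L\to\infty$, uniformly in $N$, because $2\eta>1$. We also need the lower bound
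\begin{equation}
\Delta_L(s):=w_0+\sum_{p\ni s,\ |p|\ge L}G_p^2\gtrsim\frac1{v(L_s)} .
\label{lower}
\end{equation}
If $n<4$ or $L_s>N/4$, it follows from $w_0\asymp1/v(N)$. Otherwise, for each $\ell=2^jL_s\le N/4$, we choose the $D-2$ free momenta with norms in $[\ell,2\ell)$. These modes contribute at least $c/z(\ell)^2$. Since $d(1/v)/d\log\ell=-2\kappa/z^2$, the total is at least $c\,(1/v(L_s)-1/v(N/4))$. Adding $w_0$ gives \eqref{lower}.

\begin{proposition}
\label{unique}
As $N\to\infty$, $f_N$ converges pointwise on $\Z^d$. So do $G_p$, $B(k)$ and $w_0$.
\end{proposition}

\begin{proof}
By \eqref{adm}, every subsequence has a further subsequence converging pointwise to an admissible $f$ on $\Z^d$. Along it, $W_\alpha(k)$ converges by Lemma \ref{kernels}(a), while $B(k)$ and $w_0$ converge by \eqref{tail}. We have $T(h_\alpha W_\alpha)=TI_\alpha[W_\alpha]-\alpha W_\alpha(0)Tf$. At fixed $k$ and for $\alpha\le1$, this is bounded by a multiple of $\ell_\alpha+\alpha\ell_\alpha^n$, which is integrable. By dominated convergence, the limit solves
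\begin{equation}
w_0\,Tf=\int_0^\infty T(h_\alpha W_\alpha)\,d\alpha,\qquad w_0=\frac1\lambda-\int_0^\infty\alpha\,\ee^{-\alpha\mu}W_\alpha(0)\,d\alpha\ \ge0 .
\label{continuum}
\end{equation}
It remains to show that two limit points $f$ and $\tilde f$ coincide. Put
\[
\delta=\sup_k\frac{|f(k)-\tilde f(k)|}{F(k)\jb k^{1/2}}<\infty,\qquad V_\alpha=W_\alpha-\widetilde W_\alpha .
\]
We subtract the two equations \eqref{continuum} and use $f=\tilde f$ at $0$ and $e$. This gives
\begin{equation}
\big(w_0+B^*(k)\big)(f-\tilde f)(k)=\int_0^\infty J_\alpha(k)\,d\alpha,\qquad J_\alpha=T(\tilde h_\alpha V_\alpha)+\alpha\,\ee^{-\alpha\mu}V_\alpha(0)\,T\tilde f,
\label{difference}
\end{equation}
where $B^*(k)=\sum_{p\ni(1,k)}G_p\big(\tilde f(k)+\sum_{c\ge2}f(p_c)\big)^{-1}\asymp B(k)$. The bound \eqref{lower} passes to the limit, so $w_0+B^*(k)\gtrsim1/v(k)$.

Write $\ell=\ell_\alpha$. The mean value theorem gives $\|h_\alpha-\tilde h_\alpha\|_\infty\lesssim\delta\ell^{1/2}\ee^{-c\alpha}$. The function $V_\alpha$ is a sum of convolutions of $h_\alpha-\tilde h_\alpha$ with $D-2$ factors $h_\alpha$ or $\tilde h_\alpha$. We let all differences act on the latter factors and take their $\ell^1$ norms. For $D\ge4$, no factor needs to carry more than two differences. For $D=3$, we use $\|\nabla^3h_\alpha\|_1\lesssim\ell$, which follows from Lemma \ref{kernels}(a) and $d\le4$. Hence
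\[
\|\nabla^rV_\alpha\|_\infty\lesssim\delta\,\ell^{9/2-r}\ee^{-c\alpha}\qquad(r\le3).
\]

For $\alpha\le1/F(k)$, we write $J_\alpha=T\tilde I_\alpha[V_\alpha]+\alpha(\ee^{-\alpha\mu}-1)V_\alpha(0)T\tilde f$. Lemma \ref{kernels}(b) then gives $|J_\alpha(k)|\lesssim\delta\ell^{3/2}\jb k^3$. For $\alpha\ge1/F(k)$, we bound each term of $J_\alpha$ separately and get $|J_\alpha(k)|\lesssim\delta\ell^{9/2}\alpha F(k)\ee^{-c\alpha}$. Therefore
\[
\int_0^\infty|J_\alpha(k)|\,d\alpha\lesssim\delta\jb k^3\int_{\jb k}^\infty\frac{d\ell}{z\,\ell^{3/2}}+\delta F(k)\Big(1+\int_1^{\jb k}\frac{d\ell}{z^2\ell^{1/2}}\Big)\lesssim\frac{\delta F(k)\jb k^{1/2}}{z(k)^2}.
\]
Since $v/z^2=g\le\lambda$, equation \eqref{difference} implies $\delta\lesssim\lambda\delta$. Thus $\delta=0$.
\end{proof}

\section{Intermediate field and large field bounds}
\label{sec:sigma}

In this section $N$ is finite and all bounds are uniform in $N$. In \eqref{centred}, we write $\ee^{-\lambda_0X_s^2/2}$ as the average of $\ee^{\ii\sigma_sX_s}$ over a real Gau\ss ian variable $\sigma_s$ of variance $\lambda_0$. With $x_p=G_p\sum_{s\in p}\sigma_s$, the integration over $\Phi_p$ produces the factor
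\[
\frac{\ee^{-\ii x_p}}{1-\ii x_p}=\exp\Big\{-\frac{x_p^2}2+u(x_p)-\ii\,(x_p-\arctan x_p)\Big\},\qquad u(x)=\frac{x^2-\log(1+x^2)}2 .
\]
We have $u'(x)=x^3/(1+x^2)$. Thus $u$ is convex, $0\le u(x)\le\min(x^2/2,x^4/4)$, and $u(x)\ge x^4/8$ for $|x|\le1$. Define
\[
Q_L(\sigma)=w_0\sum_s\sigma_s^2+\sum_{|p|\ge L}x_p^2,\qquad U_L=\sum_{|p|\ge L}u(x_p),\qquad \Theta_L=\sum_{|p|\ge L}(x_p-\arctan x_p).
\]
Let $\gamma_L$ be the normalised Gau\ss ian measure with density proportional to $\ee^{-Q_L/2}$. We omit the index when $L=1$, and we set $\Xi=\ee^{U-\ii\Theta}$. For a bounded or polynomial observable $O$,
\begin{equation}
\E_{\nu_N}O=\cx{\widehat O},\qquad \cx Y:=\frac{\E_\gamma[\Xi\,Y]}{\E_\gamma[\Xi]} .
\label{representation}
\end{equation}
Here $\widehat O(\sigma)$ is the Gau\ss ian average of $O$ with the complex covariance
\[
\frac{G_p}{1-\ii x_p}=G_p(1+r_p),\qquad r_p=\frac{\ii x_p}{1-\ii x_p},\qquad |r_p|\le|x_p|,\quad|1+r_p|\le1 .
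\]

For $n=4$ the variance $\lambda_0$ diverges with $N$. The next lemma shows that the effective variance of $\sigma_s$ is nevertheless of order $v(k)$ at most.

\begin{lemma}
\label{gauss}
As matrices, $Q_L^{-1}\le C\,\mathrm{diag}(v(L_s))$. Moreover $\det Q/\det Q_L\le\ee^{C\lambda L^4}$.
\end{lemma}

\begin{proof}
The diagonal of $Q_L$ is $\Delta_L$. Write $Q_L=\Delta_L^{1/2}(1+M_L)\Delta_L^{1/2}$. For $s=(c,k)$ and $s'=(c',k')$, the bounds \eqref{sums} and \eqref{lower} give
\begin{equation}
0\le M_L(s,s')\lesssim\frac{v(\bar L)}{z(\bar L)^2}\,\bar L^{-d}\le\lambda\max(\jb k,\jb{k'})^{-d}.
\label{schur}
\end{equation}
Since $\sum_{k'}\max(\jb k,\jb{k'})^{-d}\jb{k'}^{-d/2}\lesssim\jb k^{-d/2}$, the Schur test yields $\|M_L\|\lesssim\lambda$. This proves the first claim. Next, by concavity of $\log\det$,
\[
\log\frac{\det Q}{\det Q_L}\le\mathrm{Tr}\,Q_L^{-1}(Q-Q_L)=\sum_{|p|<L}\E_{\gamma_L}x_p^2\lesssim v(L)\sum_{|p|<L}G_p^2\lesssim\lambda L^d,
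\]
and $d\le4$.
\end{proof}

The size of the remaining interaction is measured by
\[
\tau_L=\sum_{s\in\{1,\dots,D\}\times\Z^d}\frac{g(L_s)^2}{L_s^4}.
\]
We have $\tau_L\le\tau_1\lesssim\lambda$. This is clear for $d\le3$. For $d=4$ we have $n=4$, and it follows from $\int_1^\infty g^2\,d\ell/\ell=\lambda/\beta$. By dominated convergence, $\tau_L\to0$ as $L\to\infty$.

For $L\in\{1,2,4,\dots\}$, we introduce the small field events
\[
\Omega_L=\big\{|\sigma_s|\le F(L_s)\text{ for all }s\big\}.
\]
They increase with $L$ and exhaust the whole space.

\begin{lemma}
\label{fields}
For every site $s=(c,k)$ and $0\le j\le2$, we have:
\begin{enumerate}
\item[(a)] $\E_\gamma[U_L+\Theta_L^2]\lesssim\tau_L$;
\item[(b)] $\E[\mathbf 1_{\Omega_L}(\ee^{4U_L}-1)]\lesssim\lambda$, both under $\gamma$ and under $\gamma_L$;
\item[(c)] $\E_\gamma[\mathbf 1_{\Omega_L^c}\,\ee^U|\sigma_s|^j]\lesssim v(k)^{j/2}\ee^{-cL^4/\lambda}$.
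\end{enumerate}
\end{lemma}

\begin{proof}
(a) From $u(x)\le x^4/4$ and \eqref{sums},
\begin{equation}
U_L\lesssim\sum_sL_s^4\big(\sigma_s/F(L_s)\big)^4 .
\label{quartic}
\end{equation}
By Lemma \ref{gauss}, $\sigma_s/F(L_s)$ has variance $O(g(L_s)/L_s^4)$, so $\E_\gamma U_L\lesssim\tau_L$. The function $\Theta_L$ is odd, hence centred, and $|\partial_s\Theta_L|\le\sum_{p\ni s,|p|\ge L}G_px_p^2$. The $L^2(\gamma)$ norm of $x_p^2$ is $O(G_p^2v(|p|))$. By \eqref{sums}, that of $\partial_s\Theta_L$ is $O(g(L_s)/F(L_s))$. The Gau\ss ian Poincar\'e inequality then gives
\[
\E_\gamma\Theta_L^2\le\E_\gamma\big[\nabla\Theta_L\cdot Q^{-1}\nabla\Theta_L\big]\lesssim\sum_s\frac{v(L_s)g(L_s)^2}{F(L_s)^2}\le\lambda\tau_L .
\]

(b) On $\Omega_L$, the bound \eqref{quartic} implies $4U_L\le C\sum_sL_s^4\,u(\sigma_s/F(L_s))$. The exponential of this non negative sum is a convex function of $\sigma$, so its Gau\ss ian expectation increases with the covariance. By Lemma \ref{gauss}, we may therefore replace $\sigma_s$ with $\sqrt{Cv(L_s)}\,\xi_s$, where the $\xi_s$ are independent standard normal variables. The term of site $s$ then becomes a variable
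\[
0\le Y_s\lesssim\min\big(\lambda\xi_s^2,\ g(L_s)^2L_s^{-4}\xi_s^4\big).
\]
For small $\lambda$, we get $\E\,\ee^{Y_s}\le1+\E[Y_s\ee^{Y_s}]\le1+Cg(L_s)^2L_s^{-4}$. The product over all sites is at most $\ee^{C\tau_L}=1+O(\lambda)$.

(c) We bound the factor $(1+x_p^2)^{-1/2}$ of each mode with $|p|<2L$ by 1. With Lemma \ref{gauss}, this gives
\[
\ee^Ud\gamma\le\ee^{C\lambda L^4}\,\ee^{U_{2L}}d\gamma_{2L}.
\]
On $\Omega_{2L}\setminus\Omega_L$, one of the $O(L^d)$ sites $s'$ with momentum below $2L$ satisfies $|\sigma_{s'}|>F(L)$. Its variance under $\gamma_{2L}$ is $O(v(L))$, and $F(L)^2/v(L)\ge L^4/\lambda$. Hence
\[
\gamma_{2L}(\Omega_{2L}\setminus\Omega_L)\lesssim L^d\ee^{-cL^4/\lambda}.
\]
The variance of $\sigma_s$ under $\gamma_{2L}$ is $O(L\,v(k))$. H\"older's inequality with exponents $4,4,2$, together with (b), yields
\[
\E_\gamma\big[\mathbf 1_{\Omega_{2L}\setminus\Omega_L}\ee^U|\sigma_s|^j\big]\lesssim\ee^{C\lambda L^4}\big(L\,v(k)\big)^{j/2}L^{d/2}\ee^{-cL^4/(2\lambda)}.
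\]
For small $\lambda$ the last factor dominates. Summing over $L,2L,4L,\dots$ proves (c).
\end{proof}

We draw two consequences. First, $|\Xi-1|\le(\ee^U-1)+|\Theta|$ and $(\ee^U-1)^2\le\ee^{4U}-1$, so that $\E_\gamma[\mathbf 1_{\Omega_1}|\Xi-1|^2]\lesssim\lambda$. We apply the Cauchy--Schwarz inequality on $\Omega_1$. On its complement we use $|\Xi-1|\le2\ee^U$ and Lemma \ref{fields}(c). For $j\le2$, this gives
\begin{equation}
\E_\gamma\big[|\Xi-1|\,|\sigma_s|^j\big]\lesssim\lambda^{1/2}v(k)^{j/2},\qquad \E_\gamma\big[\ee^U|\sigma_s|^j\big]\lesssim v(k)^{j/2}.
\label{weights}
\end{equation}
In particular, $\E_\gamma\Xi=1+O(\lambda^{1/2})$.

Second, on $\Omega_L$ the difference $U-U_L$ is bounded independently of $N$. Hence $\E_\gamma[\mathbf 1_{\Omega_L}\ee^{2U}]\le C_L$, and
\begin{equation}
\E_\gamma\big[\ee^U\mathbf 1_{\{\ee^U>R\}}\big]\le C\ee^{-cL^4/\lambda}+C_L/R
\label{UI}
\end{equation}
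for all $L$ and $R$. The weights $\Xi$ are therefore uniformly integrable.

\section{Renormalised quartic theories with a closure constraint}
\label{sec:final}

We now prove the remaining parts of Theorem \ref{main}.

\paragraph{Convergence.}
By Proposition \ref{unique} and \eqref{tail}, each entry of $Q$ converges as $N\to\infty$, and by \eqref{lower} the diagonal entries have positive limits. We extend $M=M_1$ by zero to all sites with $k\in\Z^d$. Its entries converge and are dominated by the kernel \eqref{schur}, so $M$ converges strongly on $\ell^2$. Since $\|M\|\le\frac12$, so does $(1+M)^{-1}$. Thus every finite dimensional marginal of $\gamma$ converges.

Take $O=\exp(2\ii\,\mathrm{Re}\sum_p\overline J_p\Phi_p)$, with a finitely supported source $J$. Then
\[
\widehat O=\exp\Big\{-\sum_p\frac{|J_p|^2G_p}{1-\ii x_p}\Big\},\qquad|\widehat O|\le1 .
\]
We compare $\Xi$ with $\Xi_{R,L}=\min(R,\ee^{U-U_L})\,\ee^{-\ii(\Theta-\Theta_L)}$:
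\[
\E_\gamma|\Xi-\Xi_{R,L}|\le\E_\gamma\big[\ee^U\mathbf 1_{\{\ee^U>R\}}\big]+R\,\E_\gamma\big[U_L+|\Theta_L|\big].
\]
By \eqref{UI} and Lemma \ref{fields}(a), this is small uniformly in $N$ if we choose first $R$ and then $L$ large. The function $\Xi_{R,L}\widehat O$ is bounded and depends continuously on finitely many $\sigma_s$ and $G_p$, so its expectation converges. Hence the numerator and the denominator of \eqref{representation} converge, and the limit of the denominator is not zero.

By \eqref{weights}, we also have $\E_{\nu_N}|\Phi_p|^{2j}=j!\,G_p^j\,\cx{(1+r_p)^j}\lesssim j!\,G_p^j$ for all $j$. The finite dimensional laws are thus tight and converge with all their moments. Furthermore, $\E_{\nu_N}\sum_p|p|^{-2b}|\Phi_p|^2$ is bounded whenever $2b+2>d(D-1)$. By compactness of the Sobolev embeddings, the fields $\sum_p\Phi_p\ee^{\ii p\cdot\theta}$ are tight in $H^{-b}$ for all such $b$. This proves (ii).

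\paragraph{Two and four point functions.}
We have $G_p^2v(|p|)\asymp g(|p|)|p|^{-4}\le\lambda$. Therefore \eqref{weights} implies, for $j=1,2$ and uniformly in the modes,
\[
\cx Y=\E_\gamma Y+O(\lambda^{(j+1)/2})\qquad\text{whenever }|Y|\le|x_p|^j+|x_{p'}|^j .
\]
Since $r_p=\ii x_p+O(x_p^2)$ and $x_p$ is centred, we get $\cx{r_p}=O(\lambda)$. Hence $\E_{\nu_N}|\Phi_p|^2=G_p(1+O(\lambda))$, and Proposition \ref{apriori} gives (iii). Similarly, for $p\ne p'$,
\[
\mathrm{Cov}_{\nu_N}\big(|\Phi_p|^2,|\Phi_{p'}|^2\big)=G_pG_{p'}\big(\cx{r_pr_{p'}}-\cx{r_p}\cx{r_{p'}}\big)=-G_pG_{p'}\,\E_\gamma[x_px_{p'}]+O(\lambda^{3/2}).
\]
The two modes in (iv) share $D-2$ sites, all with zero momentum. At these sites $\Delta(s)=1/\lambda$, by \eqref{conditions}. Since $\|M\|\lesssim\lambda$,
\[
\E_\gamma[x_px_{p'}]=G_pG_{p'}\big((D-2)\lambda+O(\lambda^2)\big),\qquad G_p=\frac1{m^2},\quad G_{p'}=\frac1{m^2+2}.
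\]
This is the formula in (iv). The measure $\nu$ is invariant under independent changes of the phases of the modes. If it were Gau\ss ian, its modes would be independent and this covariance would vanish.

\paragraph{Support of the measure.}
Let $n=4$, so that $w_0\to0$. Inserting $X_s^2$ amounts to applying $-\partial_s^2$ to $\ee^{\ii\sigma_sX_s}$. Two integrations by parts and \eqref{weights} give
\[
\E_{\nu_N}X_s^2=w_0-w_0^2\,\cx{\sigma_s^2}\longrightarrow0 .
\]
Let $X_{s,L}$ be the part of $X_s$ with $|p|\ge L$. With sums over $p\ni s$, $|p|\ge L$, we have
\[
\E_{\nu_N}X_{s,L}^2=\Big[\!\!\Big[\Big(\sum G_pr_p\Big)^2+\sum G_p^2(1+r_p)^2\Big]\!\!\Big]\lesssim\Big(\int_L^\infty\frac{g^{1/2}}z\,\frac{d\ell}\ell\Big)^2+\int_L^\infty\frac{d\ell}{z^2\ell}.
\]
Here we used Minkowski's inequality in $L^2(\ee^Ud\gamma)$, together with \eqref{weights} and \eqref{tail}. The right hand side tends to $0$ as $L\to\infty$, because $\eta>\frac12$. Letting $N\to\infty$ and then $L\to\infty$ in $\E_{\nu_N}(X_s-X_{s,L})^2$ proves the limit in (v).

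Along a subsequence of values of $L$, this limit holds $\nu$-almost surely. For a Gau\ss ian measure with independent non degenerate modes, the same event has probability zero, as one sees by conditioning on all the modes but one $p\ni s$. This completes the proof of Theorem \ref{main}.

\medskip
The theorem covers eight pairs $(D,d)$. The first three below are just renormalisable, and by (i) their bare coupling $\lambda_0/Z_0^2$ vanishes like $1/\log N$.

\begin{itemize}
\item $D=3$ and $d=4$, with $\beta=\pi^2$ and $\eta=3/4$. The quartic melonic bubble is the only renormalisable interaction listed in \cite{KT} for this pair. Here $\tau_1$ is finite only because the coupling decreases with the scale.
\item $D=4$ and $d=2$, with $\beta=10\pi^2/9$ and $\eta=4/5$. The necklace bubble has dimension zero in \cite{KT}, but no necklace counterterm is needed.
\item $D=6$ and $d=1$, with $\beta=14\pi^2/(5\sqrt5)$ and $\eta=6/7$. This is the model whose construction is left open in \cite{LOR,Lahoche2}. Again, no non melonic counterterm is needed.
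\item The pairs $(3,1)$, $(3,2)$, $(3,3)$, $(4,1)$ and $(5,1)$, with $\beta=0$. Here $Z_0$ and $\lambda_0$ stay bounded. The cases $(3,1)$ and $(4,1)$ were known, with Borel summability in addition \cite{Lahoche1,Lahoche2}. The cases $(3,3)$ and $(5,1)$ are the quartic melonic sectors of the two sextic theories of \cite{KT}.
\end{itemize}

\section{Conclusion and outlook}

We have written the regularised quartic theory exactly as a perturbation of a Gau\ss ian measure whose covariance solves the melonic closed equation. The flow equations \eqref{flow} control this covariance at all scales, and the decrease of the coupling makes the remaining fluctuations summable. This has two outcomes.

\begin{itemize}
\item The three quartic theories in the list of \cite{COR,KT}, taken with melonic interactions, exist as non Gau\ss ian probability measures and are asymptotically free. For them, the expectation of \cite{KT} that a melonic bare action requires no other counterterm holds beyond perturbation theory.
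\item These measures differ from free fields in an explicit way. The canonical scaling of the propagator is corrected by the factor $(\log p)^{-D/(D+1)}$, and the field satisfies one quadratic equation for each colour and each momentum.
\end{itemize}

The result is limited to a compact group of fixed size and to small renormalised coupling, and we have not proved Borel summability. It does not cover sextic or non melonic bare interactions. The latter require matrix valued intermediate fields, and extending Lemma \ref{fields} to such fields is a natural next step.

\appendix

\section{Estimates for the Schwinger kernels}

In this appendix we prove Lemma \ref{kernels}. We use the chain rule for lattice differences,
\[
\nabla_{i_1}\cdots\nabla_{i_r}\Psi(f)(k)=\int_{[0,1]^r}\partial_{t_1}\cdots\partial_{t_r}\Psi(f_t)\,dt .
\]
Here $f_t$ is the multilinear interpolation of the values $f(k+\sum_j\epsilon_je_{i_j})$, with $\epsilon_j\in\{0,1\}$ and $e_i$ the unit vectors. The function $f_t$ and its mixed derivatives are averages of $f$ and of its differences at points near $k$. With $\chi=\alpha F(k)$, admissibility gives, for $0\le r\le3$,
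\begin{equation}
|\nabla^r(h_\alpha-1)|\lesssim\jb k^{-r}\chi,\qquad |\nabla^r(h_\alpha-1+\alpha f)|\lesssim\jb k^{-r}\chi^2 .
\label{chain}
\end{equation}
It also gives $h_\alpha\le\ee^{-c\chi}$, and $|\nabla^rh_\alpha|\lesssim\jb k^{-r}\chi\,\ee^{-c\chi}$ for $r\ge1$.

\subsection{Bounds on the convolutions}

Let $\ell=\ell_\alpha$. For $\alpha\le1$, we have
\begin{equation}
\chi\le(\jb k/\ell)^2(1+\jb k/\ell),
\label{chi}
\end{equation}
and $\chi\ge(\jb k/\ell)^2$ when $\jb k\ge\ell$. For $\alpha\ge1$, we have $\chi\ge(\alpha+|k|^2)/2$. The pointwise bounds on $h_\alpha$ in (a) follow. In particular, for $r\le2$,
\[
\|\nabla^rh_\alpha\|_\infty\lesssim\ell^{-r}\ee^{-c\alpha},\qquad\|\nabla^rh_\alpha\|_1\lesssim\ell^{d-r},\qquad\|h_\alpha\|_1\le N^d .
\]
In $W_\alpha$, we put up to two differences on one factor and take its supremum norm. A third difference, if present, goes on another factor. The remaining $D-2$ factors are taken in the $\ell^1$ norm. This proves (a).

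\subsection{Bounds on the subtracted kernel}

We start from the identity
\begin{equation}
I_\alpha[V]=TV+(h_\alpha-1)\big(V-V(0)\big)+(h_\alpha-1+\alpha f)\,V(0).
\label{split}
\end{equation}
Lift $V$ to $\Z^d$ and put $V^\flat=V-V(0)-(V(e)-V(0))|k|^2$. Its third differences are $O(\ell)$, and it vanishes at $0$ and at $\pm e_i$. For $i\ne j$, symmetry gives
\[
\nabla_i\nabla_jV^\flat(0)=V^\flat(e_i+e_j)=-\nabla_i\nabla_jV^\flat(-e_i),
\]
so this number is half a third difference. All differences of $V^\flat$ of order at most two at the origin are thus $O(\ell)$. Summing along lattice paths, we get $|\nabla^rV^\flat(k)|\lesssim\ell\jb k^{3-r}$.

Moreover, $|\nabla^r(\omega-|k|^2)|\lesssim\jb k^{3-r}/N$ and $|V(e)-V(0)|\lesssim\ell N$. Hence $TV$ obeys the same bound as $V^\flat$. For $N=\infty$ the two functions coincide.

Next, $|\nabla^j(V-V(0))(k)|\lesssim\ell^2\jb k^{2-j}$ for $j\le2$. The Leibniz rule, \eqref{chain} and \eqref{split} then give
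\[
|\nabla^rI_\alpha[V](k)|\lesssim\jb k^{-r}\Big(\ell\jb k^3+\chi\big(\ell^2\jb k^2+\ell\jb k^3\big)+\chi^2\ell^4\Big).
\]
Inserting \eqref{chi} proves (b). The hypotheses hold for $W_\alpha$, because (a) gives $\|\nabla^2W_\alpha\|_\infty\lesssim\min(\ell^2,N^4/\ell^2)\le\ell N$.

\subsection{Bounds on the remainder}

We have $\int_0^{1/F(\ell)}\ell_\alpha\,d\alpha\lesssim1/(\ell z(\ell))$. By (b), the differences of order $r$ of the first integral in $R_\ell$ are bounded by
\[
C\,\frac{\jb k^{3-r}(1+\jb k/\ell)^3}{\ell\,z(\ell)} .
\]
This satisfies both bounds in (c). For every $k$, the second integral is at most
\[
C\int_{1/F(\ell)}^\infty\ell_\alpha^4\,\ee^{-c\alpha}d\alpha\lesssim\frac{\ell^2}{z(\ell)} .
\]
If $\ell=\jb k$, then $\ell_\alpha\le\jb k$ throughout the second integral, so that $|\nabla^r(h_\alpha W_\alpha)(k)|\lesssim\jb k^{4-r}\ee^{-c\alpha F(k)}$. Integrating over $\alpha$ gives $O(\jb k^{2-r}/z(k))$. This proves (c).

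\end{document}
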